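\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\title{Conformal Invariance of Rotor-Router Walk \\ on the Square Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that clockwise rotor-router walk on $\Z^2$, started in its stationary state, has a scaling limit in the sense of finite-dimensional distributions. The limit scales like Brownian motion, but its range has positive area. We identify it through the order in which it visits the points of the plane. Inside the regions enclosed by cycles of rotors, this order is conformally invariant. It is generated by a Poisson process of $\SLE_2$ crosscuts issuing from a boundary point that drifts at constant speed. The speed is found from an exact identity for spanning forests, together with an averaging argument based on the fact that the walk permutes unicycles.
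\end{abstract}

\section{Introduction}

In rotor-router walk on $\Z^2$, every vertex carries a rotor pointing to one of its four neighbors. At each step, the rotor under a chip makes a clockwise quarter turn and the chip follows it. Priezzhev, Dhar, Dhar and Krishnamurthy \cite{PDDK} introduced this walk as a model of self-organized criticality. On a finite graph it eventually settles into an Euler tour, during which the rotors away from the chip form a spanning tree. Landau and Levine \cite{LL} studied the action of the rotor-router group on such acyclic configurations. They also asked how closely rotor-router walk imitates random walk, and answered this on the ternary tree. Here we determine the large-scale behavior of the walk on $\Z^2$ in its critical state.

That state is defined as follows. Orient the uniform spanning tree of $\Z^2$ toward the origin, and give the origin an independent uniform rotor. Let $X_t$ be the position after $t$ steps of a chip started at the origin. We call $X$ the \emph{stationary walk}.

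\begin{theorem}
\label{main}
As $\delta\to0$, the finite-dimensional distributions of $(\delta X_{\lfloor t/\delta^2\rfloor})_{t\ge0}$ converge to those of a process $(\eta_t)_{t\ge0}$. This process has stationary increments, and its law is invariant under rotations and under Brownian scaling. Its occupation measure is at most four times Lebesgue measure.
\end{theorem}

The limit is explicit. Whenever the rotors form a clockwise cycle through the chip, the walk sweeps the enclosed region $D$ before leaving it. We call $D$, marked at the starting position $y$ of the chip, a \emph{pocket}. In section~3 we define, for distinct points $\zeta_1=0,\zeta_2,\ldots,\zeta_n$ of the unit disk $\D$, a probability distribution $p(\zeta_1,\ldots,\zeta_n)$ on their orderings. Crosscuts of the disk arrive from a marked boundary point according to the measure
\begin{equation}
\label{nu}
\nu=\int_0^1 \SLE_2(\D;1,e^{2\pi i\omega})\,\frac{\pi\,d\omega}{\sin^2\pi\omega},
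\end{equation}
while the marked point moves clockwise at angular speed $2\pi$. When a crosscut separates the points, those on its counterclockwise side come first, and the procedure is repeated on both sides. In the next statement the walk runs on a box in $\delta\Z^2$ that grows quickly as $\delta\to0$ (see section~2), and points of the plane stand for nearby vertices.

\begin{theorem}
\label{conformal}
Fix distinct points $z_1,\ldots,z_n,w\in\C$ and a compact set $\mathcal Z$ of $n$-tuples of distinct points of $\D$. Let $(D,y)$ be the largest pocket of the stationary walk that contains $z_1$ but not $w$. Let $\varphi:D\to\D$ be the conformal map with $\varphi(z_1)=0$ and $\varphi(y)=1$. On the event that $D$ contains all the $z_j$ and $(\varphi(z_j))_j\in\mathcal Z$, the conditional law given $(D,y)$ of the order in which the walk visits $z_1,\ldots,z_n$ is
\[ p(\varphi(z_1),\ldots,\varphi(z_n))+o(1), \]
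where the error tends to zero in probability as $\delta\to0$.
\end{theorem}

Letting the pocket grow gives a random order of the whole plane. The process $\eta$ follows this order at the rate of one unit of area per four units of time.

A diffusion law for the stationary walk was argued heuristically in \cite{PPS,PP}, and its range is known to grow linearly \cite{FLP}. Chan, Greco, Levine and Li \cite{CGLL} obtained Brownian limits from the same initial state for randomized rotor mechanisms that make the walk a martingale. That hypothesis excludes the deterministic walk. With independent uniform initial rotors the behavior is different: Bou-Rabee and Peres \cite{BP} proved that the range then has order $t^{2/3}$ and a deterministic limit shape. We know of no earlier scaling limit for the stationary walk on $\Z^2$.

The sweeping of pockets is known \cite{PPS,H+,CCG}. In section~2 we refine it to a recursion, which differs by a shift of one edge per step from the recursion for the contour of a spanning tree. The contour converges to $\SLE_8$ \cite{LSW}. The shifts add up to the drift of the marked point. The continuum construction in section~3 is modeled on the exploration of conformal loop ensembles by a Poisson process of bubbles \cite{SW}; related explorations with drift appear in \cite{MSW}. Section~4 shows that the macroscopic steps of the recursion have law $\nu$. The main new argument is in section~5, where we compute the drift, even though a single shift depends on the microscopic shape of a rough boundary. Both theorems are proved in section~6.

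\section{Pockets}

We work on a finite box in $\Z^2$, where each rotor turns clockwise through the available edges. A \emph{unicycle} is a rotor configuration with exactly one oriented cycle, together with a chip on that cycle. By \cite[Theorem 3.8 and Lemma 4.9]{H+}, a step of the walk permutes the unicycles, and each orbit traverses every directed edge exactly once. We call the orbits \emph{tours}. Recording the rotors away from the chip just before a fixed directed edge is traversed gives a bijection between tours and spanning trees.

Start from a uniformly random unicycle, and place the origin at the chip. The walk then has stationary increments, and given the position of the box, the tour is uniform. As the box grows, the rotors near the origin converge in law to those of the stationary walk \cite{Pem}. We will consider distances of order $1/\delta$ and times of order $1/\delta^2$. For each $\delta$ we take the box so large that, within distance $\delta^{-3}$ of the origin, the tree differs from its infinite-volume limit by $o(1)$ in total variation. We write $B(z,\rho)$ for a Euclidean ball, and $C,c$ for positive constants.

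Formally, a \emph{pocket} is a pair $x=(D,y)$, where $D$ is a union of faces bounded by a simple lattice cycle $\partial D$, oriented clockwise, and $y$ is a vertex of $\partial D$. Write $y^-,y^+$ for the vertices before and after $y$ on $\partial D$, and define the \emph{shift} $Sx=(D,y^+)$. The \emph{marked face} $g$ is the face on the right of the edge $(y,y^+)$. Its vertices in counterclockwise order are
\[ v_0=y,\quad v_1,\quad v_2,\quad v_3=y^+. \]

The walk \emph{enters} $x$ when the cycle of rotors is $\partial D$ and the chip is at $y$. The interior rotors then form a forest oriented toward $\partial D$. The interior edges not in this forest are dual to a spanning tree on the faces of $D$. Deleting $g$ from the dual tree leaves at most three branches. Each was attached to $g$ across some edge $(v_i,v_{i+1})$ with $0\le i\le2$, its \emph{entering edge}, and is bounded by a clockwise cycle through that edge. Marking $v_{i+1}$ makes the branch into a pocket, which we call a \emph{child} of $x$. (Marking $v_i$ instead would produce the contour of the tree.)

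\begin{lemma}
\label{sweep}
After entering $x$, the walk traverses $(v_0,v_1)$, $(v_1,v_2)$, $(v_2,v_3)$, $(v_3,v_0)$ in that order, sweeping each child immediately after its entering edge. Altogether it traverses exactly the $4|D|$ directed edges with a face of $D$ on their left. It ends at $y$, with $\partial D$ reversed and all other rotors restored.
\end{lemma}

\begin{proof}
Induct on the number of faces $|D|$. Let $T_g$ be the spanning tree formed by the rotors other than the one at $y$. Read indices mod $4$. Suppose that the chip is at $v_i$, its rotor points to $v_{i-1}$, and the other rotors form $T_g$ oriented toward $v_i$. This holds initially with $i=0$. The chip now moves to $v_{i+1}$.

If $\{v_i,v_{i+1}\}\in T_g$, the same description holds with $i+1$ in place of $i$. If not, and $i\le2$, the new cycle is the fundamental cycle of this edge in $T_g$. It bounds a child, which the walk has just entered. By induction the walk sweeps the child and reverses its boundary, after which the description again holds for $i+1$. Finally, the step from $v_3$ to $v_0$ closes the cycle $\partial D$ in the reverse direction.
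\end{proof}

The same argument applies with the outer face of the box in place of $g$. Thus a tour, started on the boundary of the box, decomposes into a nested family of pockets. After every step the rotors form a cycle of length two, or the clockwise boundary of a pocket just entered, or the reversed boundary of a pocket just finished. Hence every unicycle of the tour with a clockwise cycle appears in this decomposition. Each face $g$ of the box is the marked face of exactly one pocket, and the tree $T_g$ is uniform, by the bijection between tours and trees.

Fix a vertex $z$. The \emph{exploration toward $z$} is the nested sequence $x_0,x_1,\ldots$ of pockets of the tour having $z$ as an interior vertex. It is killed when no child contains $z$ in its interior. To find the children of a pocket, it suffices to reveal the rotor paths from $v_1$ and $v_2$ to $\partial D$. These paths lie on the boundaries of the children. Let $(\F_k)$ be the resulting filtration. By Wilson's algorithm \cite{Wil}, given the revealed paths, the interior forests of the children are independent and uniform. So the exploration is a Markov chain, with a substochastic kernel $Q$. Let $m(x)$ be the probability that it visits $x$.

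\begin{lemma}
\label{stationary}
We have $mQ\le m$ and $m(Sx)=m(x)$.
\end{lemma}

\begin{proof}
The first statement holds for the occupation measure of any Markov chain. For the second, $m(D,y)$ is the number of unicycles with cycle $\partial D$ and chip at $y$, divided by the number of tours. This does not depend on $y$.
\end{proof}

\begin{lemma}
\label{tripod}
For each $\eps>0$ there is $\Lambda$ with the following property. If $z,w$ are faces at distance $\ell$, with $\Lambda\le\ell\le\delta^{-2}$, then with probability at least $1-\eps-o(1)$ the largest pocket containing $z$ but not $w$ satisfies $B(z,\ell/\Lambda)\subset D\subset B(z,\Lambda\ell)$.
\end{lemma}

\begin{proof}
A face $g$ has $z$ and $w$ in different children exactly when $z$, $w$ and the outer face lie in three different branches at $g$ of the dual of $T_g$. At most one face of a tour has this property, and each $T_g$ is uniform. Summing over $g$, we see that it suffices to prove the inclusions in a single uniform tree, for the dual branch containing $z$ at the point $g$ where the paths from $z$ and $w$ to the outer face meet.

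By \cite[Theorem 1.1]{BM}, there is $\Lambda_0$ such that for each $\rho\ge1$, with probability at least $1-\eps/5$, any two vertices of $B(z,\rho)$ are joined by a tree path inside $B(z,\Lambda_0\rho)$. The same holds for the dual tree. Each branch at $g$ other than the outer one is enclosed by the fundamental cycle of an edge of $g$. So, applying the primal estimate around $z$ and around $w$, we find that $g$ is at distance at least $\ell/(3\Lambda_0)$ from both. The dual estimate at scale $\ell/(6\Lambda_0^2)$ now gives the first inclusion. Since $g$ lies on the dual path from $z$ to $w$, it lies in $B(z,\Lambda_0\ell)$. The primal estimate at that scale gives the second inclusion.
\end{proof}

\begin{lemma}
\label{modulus}
For the stationary walk, the variables $t^{-1/2}\max_{s\le t}|X_s|$, $t\ge1$, are tight.
\end{lemma}

\begin{proof}
The maximal pockets of diameter at most $\rho$ occupy disjoint time intervals of the tour. By Lemma~\ref{tripod}, for large $\rho$, with probability at least $1-\eps$ the initial step lies in such an interval of length at least $c_\eps\rho^2$. At most a fraction $t/(c_\eps\rho^2)$ of the steps of any tour lie among the last $t$ steps of an interval of this kind. The initial step is uniform in the tour, so $\PP(\max_{s\le t}|X_s|>\rho)\le\eps+t/(c_\eps\rho^2)$ in the limit of large boxes.
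\end{proof}

\section{The Limiting Order}

Let $\gamma$ be a crosscut of $\D$ starting at $1$ and avoiding $0$. Let $f_\gamma$ be the conformal map from $\D$ onto the component of $\D\setminus\gamma$ containing $0$ that fixes $0$ and sends $1$ to the initial point of $\gamma$. Write
\[ f_\gamma'(0)=e^{-\capa(\gamma)+i\theta(\gamma)},\qquad -\pi<\theta(\gamma)\le\pi. \]
If $\gamma$ has small diameter $s$, then $\capa(\gamma)=O(s^2)$ and $\theta(\gamma)=O(s)$. The measure $\nu$ in (\ref{nu}) is invariant under complex conjugation. An $\SLE_2$ curve with endpoints at distance $\omega$ has diameter greater than $s$ with probability $O(\omega^2/s^2)$. Together with the one-point estimate \cite{Bef}, this gives
\begin{equation}
\label{nutail}
\nu(\diam>s)\le C/s,\qquad \int\capa\,d\nu<\infty.
\end{equation}

Let $(t_j,\gamma_j)$ be a Poisson process of intensity $dt\otimes\nu$, and define the L\'evy process
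\[ W_t=-2\pi t+\lim_{\eps\to0}\sum_{t_j\le t,\ \diam\gamma_j>\eps}\theta(\gamma_j). \]
The maps $\tilde f_j(\zeta)=e^{iW_{t_j-}}f_{\gamma_j}(e^{-iW_{t_j}}\zeta)$ have positive derivative at $0$. Let $\tilde F_t$ be the composition of those with $t_j\le t$, the earliest outermost, and put $F_t(\zeta)=\tilde F_t(e^{iW_t}\zeta)$. Thus $F_{t_j}=F_{t_j-}\circ f_{\gamma_j}$, and the term $-2\pi t$ moves the marked point clockwise.

The composition converges because of the following stability property, which we will use again. A holomorphic map $f:\D\to\D$ fixing $0$ increases neither modulus nor hyperbolic distance. If $f'(0)=e^{-u}>0$, call $u$ its capacity; the Schwarz--Pick lemma gives $f(\zeta)-\zeta=O(u)$ on compact sets. Therefore, on compact sets:
\begin{quote}
$(*)$ Deleting factors of total capacity $u$ changes a composition of such maps by $O(u)$. Conjugating factors of total capacity $u$ by rotations of angle at most $\sigma$ changes it by $O(\sigma u)$.
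\end{quote}

\begin{lemma}
\label{separation}
Let $\zeta\in\D\setminus\{0\}$. Almost surely there is $j$ such that $\zeta\in F_{t_j-}(\D)$ and $\gamma_j$ separates $F_{t_j-}^{-1}(\zeta)$ from $0$.
\end{lemma}

\begin{proof}
Put $\zeta_t=F_t^{-1}(\zeta)$, $u_t=-\log|\zeta_t|$ and $d_t=|1-\zeta_t|$, up to the time $T$ at which $\zeta_t$ is cut off or reaches the unit circle. The function $u_t$ decreases, and does so only by jumps.

Crosscuts separating $\zeta_t$ from $0$ arrive at rate at least $c/d_t$, where $c$ depends on $\zeta$. Indeed, by Schramm's formula \cite{Sch}, the probability that a point lies on a given side of a crosscut is a strictly increasing function of the harmonic measure of the corresponding arc. For small $d_t$, take an arc from $1$ of length between $2d_t$ and $4d_t$, running in the direction of $\zeta_t$. Its harmonic measure is bounded below from $\zeta_t$ and is $O(d_t)$ from $0$. The corresponding crosscuts have $\nu$-mass of order $1/d_t$. For $d_t$ bounded below the claim follows by compactness. Hence $\int_0^Tdt/d_t<\infty$ almost surely, and in particular $T<\infty$.

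Now $u_t$ is the Green function between $0$ and $\zeta_t$. A crosscut of diameter $s\le d_t/4$ is hit from $0$ with probability $O(s)$, and on it the Green function with pole $\zeta_t$ is $O(su_t/d_t^2)$. So it multiplies $u_t$ by $1-O(s^2/d_t^2)$. By (\ref{nutail}), the compensator of $\sum(1-u_t/u_{t-})$ has density at most $C/d_t$. This sum is therefore finite, so $u_{T-}>0$, and $T$ is the time of a separating crosscut.
\end{proof}

We can now define $p(\zeta_1,\ldots,\zeta_n)$, where $\zeta_1=0$, by induction on $n$. Run $F_t$ until a crosscut $\gamma$ first separates the points $F_{t-}^{-1}(\zeta_j)$ into two groups. Put first the group in the component bordering the counterclockwise arc from $1$ to the endpoint of $\gamma$. Map each component conformally to $\D$, sending its point of least index to $0$ and the initial point of $\gamma$ to $1$. Then order the two groups independently by the same rule. For a fixed configuration, almost surely all nearby configurations are separated by the same crosscut in the same way. By induction, $p$ is continuous.

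\begin{lemma}
\label{plane}
Let $u=(0,u_2,\ldots,u_n)$ consist of distinct points of $\C$. Then $p(\lambda u')$ has a limit $p_\infty(u)$ as $\lambda\to0$ in $\C\setminus\{0\}$ and $u'\to u$ with $u'_1=0$. In particular, $p_\infty$ is invariant under rotations and dilations.
\end{lemma}

\begin{proof}
The process $J_t=1/F_t'(0)$ is a L\'evy process in the multiplicative group $\C\setminus\{0\}$, and $\log|J_t|$ is a subordinator of finite mean. For $|\lambda|\le\eps$, let $T$ be the first time that $|\lambda J_t|\ge\eps$. The overshoot $|\lambda J_T|/\eps$ is tight, uniformly in $\lambda$ and $\eps$. By Koebe's theorems, as $\eps\to0$, with high probability no separation occurs by time $T$, and
\begin{equation}
\label{koebe}
F_T^{-1}(\lambda u_j')=\lambda J_Tu_j'\,(1+O(|\lambda J_T|)).
\end{equation}
By the Markov property, $p(\lambda u')$ is within $o_\eps(1)$ of the expected value of $p$ at this configuration. For fixed $\eps$, the configuration lies in a compact set with high probability, and $p$ is uniformly continuous there. It follows that $p(\lambda u')-p(\lambda u)\to0$ as $\lambda\to0$ and $u'\to u$.

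Consequently, if $\lambda_k\to0$, the functions $\lambda\mapsto p(\lambda_k\lambda u)$ have subsequential limits, locally uniformly. Each limit $q$ is bounded and continuous, and satisfies $q(\lambda)=\EE q(\lambda J_t)$ for all $t$. The jumps of $J$ come in conjugate pairs and include nonreal values of modulus greater than $1$ arbitrarily close to $1$. They therefore generate a dense subgroup, and $q$ is constant by the Choquet--Deny theorem. Applying this to (\ref{koebe}) gives $p(\lambda u)=p(\eps u)+o_\eps(1)$, uniformly in $|\lambda|\le\eps$.
\end{proof}

\section{One Step of the Exploration}

Fix $0<r<R$, and let $\K=\K(r,R)$ be the set of pockets with
\[ B(z,r/\delta)\subset D\subset B(z,R/\delta). \]
In this section and the next, $o(1)$ terms are uniform over $\K$ as $\delta\to0$. Let $\varphi:D\to\D$ be conformal, with $\varphi(z)=0$ and $\varphi(y)=1$.

Let $G_D$ be the inverse of $4I-A$ on the interior vertices of $D$, where $A$ is the adjacency matrix. Extend it by zero, and write $G(v)=G_D(z,v)$. Only the component of $z$ among the interior vertices will matter, since the other components have images of diameter $o(1)$. An \emph{exit edge} joins a vertex $v$ of this component to $\partial D$. Random walk from $u$ leaves by that edge with probability $G_D(u,v)$. For exit edges $a,a'$, let $Z(a,a')$ be the value of $G_D$ at their interior endpoints.

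We use four known facts. They hold for all simply connected lattice domains, including slit ones. Where the source treats a convergent sequence of domains, uniformity over $\K$ follows from Carath\'eodory compactness.
\begin{itemize}
\item[(F1)] Discrete harmonic measure agrees with continuous harmonic measure up to $o(1)$. Away from $z$ we have $G(v)=-\frac1{2\pi}\log|\varphi(v)|+o(1)$, and $G_D(z,z)=-\frac1{2\pi}\log|\varphi'(z)|+\text{const}+o(1)$ \cite{KL,CS}. By the Beurling estimate, $G=o(1)$ within bounded distance of $\partial D$, and the image of a random walk started there has diameter $o(1)$ in probability.
\item[(F2)] If $u,v$ are adjacent to $\partial D$, and their images are at an angle $2\pi\omega$ bounded away from zero, then $G_D(u,v)=(\pi+o(1))\,G(u)G(v)/\sin^2\pi\omega$ \cite[Theorem 1.1 and its proof]{KL}.
\item[(F3)] The image of loop-erased walk from such a $u$, conditioned to exit at such a $v$, converges as a curve to chordal $\SLE_2$ \cite{Zhan,Kar,CW}.
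\item[(F4)] For exit edges $a,a',a''$, summing over the arc $[a',a'']$ not containing $a$ gives
$Z(a,[a',a''])^2\le C\,Z(a,a')Z(a,a'')/Z(a',a'')$ \cite[Theorem 3.5]{Ch}.
\end{itemize}

The amount of time that a step should take is measured by forests. Consider spanning forests in which every interior vertex is joined to exactly one of $z$ and $\partial D$. Give each the weight $1/N$, where $N$ counts the forests rooted at $\partial D$ alone. Let $\mathcal A$ be the tree containing $z$. By the matrix-tree theorem, $\{v\in\mathcal A\}$ has weight $G(v)$. Let $b_1$ be the weight of $\{v_1\in\mathcal A,\ v_2\notin\mathcal A\}$, define $b_2$ symmetrically, and put
\begin{equation}
\label{clock}
b=b(x)=G(v_1)+b_2=G(v_2)+b_1.
\end{equation}
Thus $b$ is the weight of the event that $\mathcal A$ touches $g$, and $b=o(1)$. If $K_1$ is the rotor path from $v_1$ to $\partial D$, then summing over its possible values gives
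\begin{equation}
\label{btwo}
b_2=\EE\,G_{D\setminus K_1}(z,v_2).
\end{equation}

Let $K$ be the union of $g$ and the rotor paths from $v_1$ and $v_2$. Let $s$ be the probability, given $K$, that random walk from $z$ hits $K$ strictly before $\partial D$, and let $M=\max_KG$.

\begin{lemma}
\label{tail}
For all $t>0$ we have $\PP(\max(s,M)>t)\le Cb/t$.
\end{lemma}

\begin{proof}
By Wilson's algorithm and (\ref{clock}), it suffices to prove the bound $CG(u)/t$ with $K$ replaced by the trace of a random walk from $u\in\{v_1,v_2\}$. For $M$ this is the maximal inequality, since $G$ is superharmonic. For $s$ we may assume $0<G(u)\le t\le c$.

Let $a_0$ be the exit edge from $u$ to $y$ or $y^+$. List the exit edges $a_1,a_2,\ldots$ in either direction from $a_0$, up to an edge $a_*$ whose image is $-1+o(1)$. Let $H_j$ be the harmonic measure of $a_j$ from $z$, and put $Z_j=Z(a_0,a_j)$ and $T_j=Z(a_0,[a_j,a_*])$. As long as $H_1+\cdots+H_j\le1/4$, (F4) and (F2) give $T_j^2\le CZ_jG(u)/H_j$. Hence
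\[ \frac1{T_{j+1}}-\frac1{T_j}\ge\frac{Z_j}{T_j^2}\ge\frac{H_j}{CG(u)}, \qquad\text{so}\qquad T_{j+1}\le\frac{CG(u)}{H_1+\cdots+H_j}. \]
Consecutive $H_j$ are comparable, because their interior endpoints are joined by a short interior path. So there is an arc $I$, of harmonic measure at most $Ct$ from $z$, such that the walk from $u$ exits outside $I$ with probability at most $CG(u)/t$.

Let $U$ be the set of interior vertices from which $I$ has harmonic measure at least $1/2$. The walk from $z$ hits $U$ with probability at most $2Ct$. The walk from $u$ visits an interior vertex outside $U$ with probability at most $2CG(u)/t$. The lemma follows after rescaling $t$.
\end{proof}

Call a step \emph{$\eps$-large} if $\diam\varphi(K)>\eps$, and \emph{$\eps$-small} otherwise. We use only values of $\eps$ with $\nu(\diam=\eps)=0$. On a small step $s$ and $M$ are at most $C\eps+o(1)$, by (F1). So for small $\delta$, Lemma~\ref{tail} gives
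\begin{equation}
\label{small}
\EE[s^2+M^2;\ \eps\text{-small}]\le C\eps b.
\end{equation}
We regard $\varphi(K)$ as close to a crosscut $\gamma$ if it consists of a curve uniformly close to $\gamma$, up to parametrization, and small sets near $1$.

\begin{lemma}
\label{large}
The law of $\varphi(K)$ on $\eps$-large steps, divided by $b$, converges weakly to the restriction of $\nu$ to $\{\diam>\eps\}$, uniformly over $\K$.
\end{lemma}

\begin{proof}
First consider $K_1$, and fix $\sigma\ll\eps$. Restrict to exit points whose image is at distance at least $\sigma$ from $1$. By (F2) and (F3), the law of $\varphi(K_1)$ divided by $G(v_1)$ converges to the corresponding part of $\nu$. By the proof of Lemma~\ref{tail}, the image of the walk from $v_1$ reaches distance $\eps/2$ from $1$ with probability at most $CG(v_1)/\eps$. From there it exits within $\sigma$ of $1$ with probability at most $C\sigma/\eps+o(1)$. So this contribution is negligible as $\sigma\to0$, and the statement holds for $K_1$, with $G(v_1)$ in place of $b$.

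Given $K_1$, the rest of the path from $v_2$ is a loop-erased walk in $D\setminus K_1$. Its image has diameter greater than $\sigma$ with conditional probability $o(1)$. Since $\PP(\diam\varphi(K_1)>\sigma)\le Cb/\sigma$, both pieces have diameter greater than $\sigma$ with probability $o(b)$.

If $\diam\varphi(K_1)\le\sigma$, the conformal map of the slit domain is within $o_\sigma(1)$ of $\varphi$. The first paragraph then applies to the second piece, with the factor $G_{D\setminus K_1}(z,v_2)$. By (\ref{btwo}) this factor has mean $b_2$, to which the event $\diam\varphi(K_1)>\sigma$ contributes only $o(b)$. The two rates add up to $b$, by (\ref{clock}).
\end{proof}

When $\varphi(K)$ is close to $\gamma$, two of the children are close to the two components of $\D\setminus\gamma$, and any other child has a small image. Their marked vertices lie on $g$, so they correspond to the initial point of $\gamma$. By Lemma~\ref{sweep}, the child on the counterclockwise side is swept first. If $\varphi_{\rm new}$ is the map associated with the next pocket, then $\varphi\circ\varphi_{\rm new}^{-1}$ is close to $f_\gamma$.

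In particular, a step from $\K$ halves the conformal radius at $z$ with probability at least $cb$. This can happen only a bounded number of times within $\K$. Therefore
\begin{equation}
\label{total}
\sum_{x\in\K}m(x)b(x)\le C(r,R).
\end{equation}

\section{The Drift}

Let $h(x)$ be the harmonic measure from $z$ of the marked vertex $y$. We will see in section~6 that the shift in the step leading to $x$ moves the marked point through harmonic measure $h(x)$. In this section we show that $h$ and $b$ have asymptotically the same sums along the exploration.

Define $\alpha(x)=G(v_1)$, and define $\beta$ by $\beta(Sx)=G(v_2)$. Thus $\alpha(x)$ and $\beta(x)$ are the harmonic measures of the first and last edges at $y$ pointing into $D$, and both vanish if there is no such edge. Call $y$ \emph{reflex} if there are two such edges, and let $\psi(x)=h(x)$ if $y$ is reflex and $\psi(x)=0$ otherwise. Whether there are zero, one or two such edges,
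\begin{equation}
\label{corners}
2h=\alpha+\beta+\psi.
\end{equation}
All of these functions are set to zero once the exploration is killed.

\begin{lemma}
\label{identity}
If $x'$ is the pocket following $x\in\K$, then $\EE\,\psi(x')=b_1+b_2$. Consequently,
\begin{equation}
\label{decomp}
\begin{split}
2h(x')-2b(x)={}&\big[\psi(x')-\EE\psi(x')\big]+\big[(\alpha+\beta)(x')-(\alpha+\beta)(x)\big]\\
&+\big[\beta(x)-\beta(Sx)\big].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By Wilson's algorithm, $\EE\psi(x')$ is the probability that the marked vertex of $x'$ is reflex and is the first point at which the rotor path from $z$ meets the boundary of $x'$. The marked vertex of a child is reflex exactly when both boundary edges at it are sides of $g$. There are two cases.

In the first, the marked vertex is $v_1$ and the boundary continues to $v_2$. The event in question is that the path from $z$ passes through $v_1$ and the rotor at $v_1$ points to $v_2$. Indeed, the path must then arrive at $v_1$ from the right of $v_0\to v_1\to v_2$, which is inside the child. Deleting the rotor at $v_1$ is a bijection from these forests to those counted by $b_1$.

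In the second, the marked vertex is $v_2$ and the boundary continues to $y^+$. The event is that the path from $z$ passes through $v_2$, the rotor at $v_2$ points to $y^+$, and the path from $v_1$ avoids $v_2$. Deleting the rotor at $v_2$ is a bijection to the forests counted by $b_2$.

Finally, (\ref{clock}) gives $2b(x)=\alpha(x)+\beta(Sx)+b_1+b_2$. Subtract this from (\ref{corners}), applied to $x'$.
\end{proof}

The first bracket in (\ref{decomp}) is a martingale difference, and the second telescopes. The third has the same order as $b$, and it is not small step by step. We will show that it averages out because the exploration cannot distinguish $x$ from its shift.

\begin{lemma}
\label{meet}
Let $x\in\K$ with $\beta(x)>0$. Run explorations from $S^{-1}x$ and from $x$, using the same interior forest. For small $\delta$, with probability at least $c$ they reach a common pocket, each in at most four steps.
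\end{lemma}

\begin{proof}
Choose coordinates so that $y=(0,0)$ and $y^-=(-1,0)$. Name the vertices
\[ u_1=(1,0),\quad u_2=(1,-1),\quad u_3=(0,-1),\quad u_4=(-1,-1),\quad u_5=y^-. \]
Since $\beta(x)=G(u_3)>0$, the vertex $u_3$ is joined to $z$ by interior vertices. Hence $z$ is on the same side as $u_3$ of every \emph{chord}, meaning an interior edge with both endpoints on $\partial D$. Also $y^+$ is either $(1,0)$ or $(0,1)$.

Consider the event that for $1\le i\le4$, if $u_i$ is interior then its rotor points to $u_{i+1}$. By Wilson's algorithm it has probability at least $4^{-4}$. The paths revealed in the next few steps hit $z$ with probability $o(1)$, and we discard that event.

The marked face of $S^{-1}x$ is $g^-=[-1,0]\times[-1,0]$. Let $D^\flat$ be $D$ with $g^-$ removed, along with the part beyond $\{u_4,u_5\}$ if that edge is a chord. The removed faces form a branch of the dual tree, attached to $g^0=[0,1]\times[-1,0]$ and not containing $z$. So the exploration from $S^{-1}x$ moves to $(D^\flat,y)$. It remains to compare the explorations from $(D^\flat,y)$ and $(D,y)$. If they have the same marked face, they meet at the next step provided that this face is $g^0$, or that $g^0$ is not in the child containing $z$.

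If $y^+=(1,0)$, the marked face is already $g^0$. Suppose then that $y^+=(0,1)$. Unless they meet at the first step, both explorations use the entering edge $(y,u_1)$ and mark $u_1$. If $u_1$ is interior to $D$, or if $\partial D$ continues from $u_1$ to $u_2$, the marked face is now $g^0$, and we are done.

Otherwise $\partial D$ continues from $u_1$ to $(2,0)$, and the marked face is $[1,2]\times[-1,0]$. If $u_2$ is interior, its rotor points to $u_3$. The child containing $g^0$ then consists only of $g^0$ and the removed faces, so the explorations meet. If $u_2\in\partial D$, both use the entering edge $(u_1,u_2)$. The boundary must continue from $u_2$ to $(1,-2)$, so the marked face becomes $[0,1]\times[-2,-1]$. Again the child containing $g^0$ consists only of $g^0$ and the removed faces, and they meet at the third step.
\end{proof}

\begin{lemma}
\label{average}
Let $\tau$ be a stopping time of the exploration, and let $E\in\F_\tau$. Then, uniformly in $\tau$ and $E$,
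\[ \EE\Big[1_E\sum_{k\ge\tau,\ x_k\in\K}\big(\beta(x_k)-\beta(Sx_k)\big)\Big]=o(1). \]
\end{lemma}

\begin{proof}
Let $\mu(x)$ be the probability that $E$ occurs and $x$ is visited at or after time $\tau$. Then $w=\mu/m$ takes values in $[0,1]$. We have $\mu=\mu_0+\mu Q$, where $\mu_0$ has mass at most one. So $\mu-\mu Q^j$ is a positive measure of mass at most $j$. Expanding the square and using $mQ\le m$,
\[ \sum_{x,x'}m(x)Q^j(x,x')\big(w(x)-w(x')\big)^2\le2\sum_x(\mu-\mu Q^j)(x)\,w(x)\le2j. \]
For $x$ as in Lemma~\ref{meet}, compare both $w(x)$ and $w(S^{-1}x)$ with the value of $w$ at the common pocket. Since $m$ is shift invariant, we obtain
\[ \sum_{x\in\K,\ \beta(x)>0}m(x)\big(w(x)-w(S^{-1}x)\big)^2\le C. \]
Both $\K$ and $m$ are shift invariant, so the expectation in the lemma equals
\[ \sum_{x\in\K}m(x)\beta(x)\big(w(x)-w(S^{-1}x)\big). \]
By Cauchy--Schwarz, its square is at most $C\max_\K\beta\cdot\sum_\K m\beta$. Here $\max_\K\beta=o(1)$ by (F1). Also $\sum_\K m\beta\le\sum_\K mb\le C$, by the inequality $\beta(Sx)\le b(x)$ and (\ref{total}).
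\end{proof}

\begin{prop}
\label{drift}
Let $\tau$ be a stopping time. On the event $x_\tau\in\K$, the sums
\[ \sum_{j=\tau}^{k-1}\big(h(x_{j+1})-b(x_j)\big) \]
tend to zero in probability, uniformly in $k$ up to the exit time from $\K$.
\end{prop}

\begin{proof}
We sum the three brackets in (\ref{decomp}). By Lemma~\ref{large}, a step from $\K$ brings the boundary within distance $\delta^{-1/2}$ of $z$ with probability $o(b)$. If it does not, then $h(x')=o(1)$ by the Beurling estimate. Since $\EE\psi(x')\le b$, we get $\EE\psi(x')^2=o(b)$. By (\ref{total}), the martingale has variance $o(1)$, and the telescoping sum is $o(1)$ in probability.

The third bracket is bounded in absolute value by $(\beta+b)(x_j)$. These quantities are $o(1)$, and their sum has bounded mean. Fix $\sigma>0$, and cut time into blocks at the stopping times when this sum has grown by $\sigma$. There are more than $\sigma^{-3/2}$ blocks with probability $O(\sqrt\sigma)$. The partial sums of the third bracket within a block are at most $2\sigma$ in absolute value.

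Apply Lemma~\ref{average} at the beginning and at the end of a block, with the same event $E$ determined at the beginning. This shows that the conditional mean of each block sum tends to zero in $L^1$. After subtracting these means, the first $\sigma^{-3/2}$ block sums form a martingale of variance $O(\sqrt\sigma)$. Apply Doob's inequality, and let $\delta\to0$ and then $\sigma\to0$.
\end{proof}

\section{Convergence}

Let $\tau$ be a stopping time of the exploration. Write $\varphi_k$ and $K_k$ for the map and the revealed set associated with $x_k$, and put
\[ t^\delta_k=\sum_{j=\tau}^{k-1}b(x_j),\qquad F^\delta_k=\varphi_\tau\circ\varphi_k^{-1}. \]

\begin{prop}
\label{chain}
For each $\delta$, let $E\in\F_\tau$ be an event on which $x_\tau\in\K(r_0,R)$, with $\PP(E)$ bounded away from zero. Fix $\eps_0>0$. Conditionally on $E$, the sequence of triples $(t_k^\delta,\varphi_k(K_k),F_k^\delta)$, indexed by the $\eps_0$-large steps $k\ge\tau$, converges in law to the sequence $(t_j,\gamma_j,F_{t_j-})$, indexed by the crosscuts of diameter greater than $\eps_0$. The maps converge uniformly on compact sets.
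\end{prop}

\begin{proof}
Fix $T$, a small $r<r_0$ and a small $\eps<\eps_0$. Stop the exploration when it leaves $\K(r,R)$ or when $t_k^\delta>T$. Below, large and small refer to $\eps$. By Lemma~\ref{large}, the large steps form a marked point process in the time $t^\delta$ whose compensator converges to $dt\otimes\nu|_{\diam>\eps}$. The increments of $t^\delta$ are $o(1)$. So the large steps converge to the Poisson process, up to the stopping time.

A step lowers $G_D(z,z)$ by the expected value of $G$ at the point where random walk from $z$ exits the new pocket. This is at most $sM$. By (\ref{small}), the total decrease due to small steps has mean $O(\eps)$. Apply (F1) between consecutive large steps. We find that the maps $\varphi_k\circ\varphi_{k+1}^{-1}$ of the small steps have total capacity $O(\eps)+o(1)$ in probability. It also follows that the exploration is unlikely to leave $\K(r,R)$ before time $T$ when $r$ is small.

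It remains to identify $W_k^\delta=\arg(F_k^\delta)'(0)$. Fix $\sigma>0$, and divide time into windows. At the start of a window, choose a boundary vertex $a$ with $\varphi_k(a)=-1+o(1)$. Let $I_k$ be the clockwise arc of the current boundary from $y^+$ to $a$, and let $\Theta_k$ be its discrete harmonic measure from $z$. End the window after a large step, or when $|\Theta_k-\frac12|>\sigma$. Put
\[ \xi_k=\PP(\text{the rotor path from $z$ ends in }I_k\mid\F_{k+1})-\Theta_k. \]
Then $\EE[\xi_k\mid\F_k]=0$ and $|\xi_k|\le s$.

Consider a small step, with entering edge $(v_i,v_{i+1})$. The new boundary follows the rotor path from $v_{i+1}$, then the old boundary through $a$, and then the rotor path from $v_i$ backward. So the path from $z$ ends in $I_k$ exactly when it first meets the new boundary on the arc from $v_{i+1}$ to $a$. This arc consists of $I_{k+1}$ and the new marked vertex. Hence
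\begin{equation}
\label{theta}
\Theta_{k+1}-\Theta_k=\xi_k-h(x_{k+1}).
\end{equation}

By Lemma~\ref{large} and (F1), $\EE[\xi_k;\text{ large}\mid\F_k]/b(x_k)$ converges to a continuous function of $\varphi_k(a)$. That function vanishes at $-1$, since complex conjugation preserves $\nu$ and changes the sign of the integrand. Choose $\sigma$ so small that its absolute value is less than $\eps/2$ throughout each window. Then $|\EE[\xi_k;\text{ small}\mid\F_k]|\le\eps b(x_k)$. By (\ref{small}), the sum of the $\xi_k$ over small steps is therefore a martingale of variance $O(\eps)$ plus a term of total variation $O(\eps)$. In a window not ended by a large step, $\Theta$ changes by at least $\sigma/2$. So (\ref{theta}) and Proposition~\ref{drift} show that the number of windows is tight as $\delta\to0$.

The maps $e^{iW_k^\delta}\varphi_k$ have derivatives of constant argument at $z$. A small step removes a set whose image is far from that of $a$. By Loewner's equation, it moves the image of $a$ under these maps by at most a constant times its capacity. By (F1), this image has argument $W_k^\delta-2\pi\Theta_k+o(1)$. Thus over the small steps of a window, $W^\delta$ and $2\pi\Theta$ have the same increment, up to $o(1)$ and a constant times their capacity. A large step close to $\gamma$ changes $W^\delta$ by $\theta(\gamma)+o(1)$. Summing over windows, and using (\ref{theta}) and Proposition~\ref{drift}, we obtain
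\[ W_k^\delta=-2\pi t_k^\delta+\sum_{\tau\le j<k,\ j\text{ large}}\theta(\varphi_j(K_j))+O(\sqrt\eps)+o(1)\pmod{2\pi} \]
in probability, uniformly in $k$. Here $\theta$ is evaluated on the approximating crosscut.

The capacities, the large crosscuts and the angles have now all been matched with those defining $F_t$. Apply $(*)$ to both compositions, and let $\delta\to0$ and then $\eps\to0$.
\end{proof}

\begin{prop}
\label{order}
Fix $r,R$ and a compact set $\mathcal Z$ of configurations. Let $z_1,\ldots,z_n$ be vertices, and let $\tau$ be a stopping time of the exploration toward $z_1$. On the event that $x_\tau\in\K(r,R)$ contains all the $z_j$ and $(\varphi_\tau(z_j))_j\in\mathcal Z$, the following holds up to an error tending to zero in probability. Given $\F_\tau$, the $z_j$ are interior to disjoint pockets, and these are swept in an order of law $p(\varphi_\tau(z_1),\ldots,\varphi_\tau(z_n))$.
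\end{prop}

\begin{proof}
Induct on $n$, the case $n=1$ being trivial. Suppose the statement fails. Then along a sequence $\delta\to0$ there are events $E\in\F_\tau$, of probability bounded below, on which the conditional probability of some ordering differs from the value given by $p$ by a fixed amount and with a fixed sign. By compactness, after passing to a subsequence and shrinking $E$, we may assume that on $E$ the configuration lies in an arbitrarily small neighborhood of a fixed $\zeta\in\mathcal Z$.

Condition on $E$. By Proposition~\ref{chain} and Lemma~\ref{separation}, with high probability the points are first separated by a large step and fall into two children. The partition, the order of these children, and the configurations of the points in them are close in law to those in the definition of $p(\zeta)$.

By Koebe's theorem, with high probability each of the two children belongs to $\K(r',2R)$ for its point of least index, for some fixed $r'>0$. The exploration toward that point has so far agreed with the exploration toward $z_1$, so it reaches this child at a stopping time. The two interior forests are conditionally independent. The inductive hypothesis and the continuity of $p$ now show that the law of the order given $E$ is arbitrarily close to $p(\zeta)$, a contradiction.
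\end{proof}

\begin{proof}[Proof of Theorem~\ref{conformal}]
The first pocket of the exploration toward $z_1$ that omits $w$ is reached at a stopping time. By Lemma~\ref{tripod}, it lies in $\K(r,R)$ with probability close to one when $r$ is small and $R$ is large. Apply Proposition~\ref{order}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that the order in which the tour visits any distinct macroscopic points $z_1,\ldots,z_n$ converges in law to $p_\infty(0,z_2-z_1,\ldots,z_n-z_1)$. Take $w$ at a large macroscopic distance $\ell$ from $z_1$. By Lemma~\ref{tripod} and Koebe's theorem, with probability at least $1-\eps$ the largest pocket containing $z_1$ but not $w$ has
\[ \varphi(z_j)=\lambda(z_j-z_1)(1+O(\Lambda/\ell)),\qquad \frac c{\Lambda\ell}\le|\lambda|\le\frac{C\Lambda}\ell. \]
Apply Proposition~\ref{order}, and then Lemma~\ref{plane} as $\ell\to\infty$. The same argument applies to points that depend on $\delta$ and converge to distinct limits.

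Write $\eta^\delta_t=\delta X_{\lfloor t/\delta^2\rfloor}$, and fix $T$. By Lemma~\ref{modulus}, we can choose $\rho$ so that $\eta^\delta$ stays in $B(0,\rho)$ until time $T$ with probability close to one. Sample $N$ independent uniform directed edges with tails in $B(0,\rho/\delta)$. List their rescaled tails as $U_1,\ldots,U_N$, in the order in which the walk traverses the edges after time $0$. Apply the first paragraph to these points and the origin. Since they are interior to disjoint pockets with high probability, the list converges in law, and its limit is rotation invariant.

There are $(4\pi\rho^2+o(1))\delta^{-2}$ edges to sample from, and the tour traverses each once. Put $s_j=4\pi\rho^2j/N$, and let $\Phi$ be bounded and continuous. On the event that the walk stays in the ball, the Glivenko--Cantelli theorem and the law of large numbers show that
\[ \int_0^T\Phi(t,\eta_t^\delta)\,dt-\frac{4\pi\rho^2}N\sum_{j:\ s_j\le T}\Phi(s_j,U_j) \]
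tends to zero in probability as $\delta\to0$ and then $N\to\infty$. Hence these integrals converge jointly in law, and the limit is rotation invariant.

By Lemma~\ref{modulus} and stationarity of increments, $\eta_t^\delta$ differs from its average over $[t,t+\sigma]$ by $O(\sqrt\sigma)$ in probability. So the finite-dimensional distributions converge. The limit $\eta$ is continuous in probability, and we take a measurable version. It inherits rotation invariance and stationarity of increments, and it is invariant under Brownian scaling because the limit exists along all $\delta\to0$. Finally, the walk leaves each vertex at most four times, which gives the bound on the occupation measure.
\end{proof}

\section{Concluding Remarks}

We have not proved that $\eta$ has continuous paths, or that the convergence holds in the uniform topology. We expect both, but they require control of the walk at exceptional times, when it passes through narrow parts of a pocket.

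The speed of the drift came from Lemma~\ref{identity}, which uses both the four edges at a vertex and the four sides of a face. The recursion of section~2 applies to any planar graph. We conjecture that on the triangular and hexagonal lattices the limit has the same form, with the drift multiplied by the conductivity of the lattice, that is, by $\sqrt3$ and $1/\sqrt3$ respectively. If so, rotor-router walk would have a conformally invariant limit on each of these lattices, and the limit would depend on the lattice.

\begin{thebibliography}{99}
\bibitem{BM} M. T. Barlow and R. Masson, Spectral dimension and random walks on the two dimensional uniform spanning tree, \emph{Comm. Math. Phys.} 305 (2011).
\bibitem{Bef} V. Beffara, The dimension of the SLE curves, \emph{Ann. Probab.} 36 (2008).
\bibitem{BP} A. Bou-Rabee and Y. Peres, Eulerian walkers on $\Z^2$ have range exponent $2/3$, arXiv:2608.23545.
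\bibitem{CCG} M. Chan, T. Church and J. A. Grochow, Rotor-routing and spanning trees on planar graphs, \emph{Int. Math. Res. Not.} (2015).
\bibitem{CGLL} S. H. Chan, L. Greco, L. Levine and P. Li, Random walks with local memory, \emph{J. Stat. Phys.} 184 (2021).
\bibitem{Ch} D. Chelkak, Robust discrete complex analysis: a toolbox, \emph{Ann. Probab.} 44 (2016).
\bibitem{CS} D. Chelkak and S. Smirnov, Discrete complex analysis on isoradial graphs, \emph{Adv. Math.} 228 (2011).
\bibitem{CW} D. Chelkak and Y. Wan, On the convergence of massive loop-erased random walks to massive SLE(2) curves, \emph{Electron. J. Probab.} 26 (2021).
\bibitem{FLP} L. Florescu, L. Levine and Y. Peres, The range of a rotor walk, \emph{Amer. Math. Monthly} 123 (2016).
\bibitem{H+} A. E. Holroyd, L. Levine, K. M\'esz\'aros, Y. Peres, J. Propp and D. B. Wilson, Chip-firing and rotor-routing on directed graphs, in \emph{In and Out of Equilibrium 2}, Birkh\"auser, 2008.
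\bibitem{Kar} A. Karrila, UST branches, martingales, and multiple SLE(2), \emph{Electron. J. Probab.} 25 (2020).
\bibitem{KL} M. J. Kozdron and G. F. Lawler, Estimates of random walk exit probabilities and application to loop-erased random walk, \emph{Electron. J. Probab.} 10 (2005).
\bibitem{LL} I. Landau and L. Levine, The rotor-router model on regular trees, \emph{J. Combin. Theory Ser. A} 116 (2009).
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, \emph{Ann. Probab.} 32 (2004).
\bibitem{MSW} J. Miller, S. Sheffield and W. Werner, CLE percolations, \emph{Forum Math. Pi} 5 (2017).
\bibitem{Pem} R. Pemantle, Choosing a spanning tree for the integer lattice uniformly, \emph{Ann. Probab.} 19 (1991).
\bibitem{PP} V. S. Poghosyan and V. B. Priezzhev, Euler tours and unicycles in the rotor-router model, arXiv:1310.1225.
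\bibitem{PPS} A. M. Povolotsky, V. B. Priezzhev and R. R. Shcherbakov, Dynamics of Eulerian walkers, \emph{Phys. Rev. E} 58 (1998).
\bibitem{PDDK} V. B. Priezzhev, D. Dhar, A. Dhar and S. Krishnamurthy, Eulerian walkers as a model of self-organized criticality, \emph{Phys. Rev. Lett.} 77 (1996).
\bibitem{Sch} O. Schramm, A percolation formula, \emph{Electron. Comm. Probab.} 6 (2001).
\bibitem{SW} S. Sheffield and W. Werner, Conformal loop ensembles: the Markovian characterization and the loop-soup construction, \emph{Ann. of Math.} 176 (2012).
\bibitem{Wil} D. B. Wilson, Generating random spanning trees more quickly than the cover time, \emph{Proc. 28th ACM STOC} (1996).
\bibitem{Zhan} D. Zhan, The scaling limits of planar LERW in finitely connected domains, \emph{Ann. Probab.} 36 (2008).
\end{thebibliography}

\end{document}
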